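\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qbr}{\breve{\mathbb{Q}}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\pr}{\mathrm{pr}}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
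\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[Common zeros of $p$-adic $L$-functions]{Common zeros of $p$-adic $L$-functions and transcendence on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an odd prime $p$, we prove a $p$-adic counterpart of the conjecture that different $L$-functions do not share their zeros. If two non-critically refined newforms of level prime to $p$ differ in weight or in the ratio of their Hecke roots at $p$, then their $p$-adic $L$-functions have only finitely many common zeros. For the remaining pairs, the same holds unless the two functions differ by a quotient of bounded power series. The proof shows that a $p$-adic $L$-function converges, at the boundary of weight space, to a crystalline period viewed as a function on the Fargues--Fontaine curve. We then prove a transcendence theorem for the values of these functions: at every point other than $\infty$, the periods of a crystalline representation with monodromy group $G$ have transcendence degree at least $\dim G-1$.
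\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The complex $L$-function of a newform has infinitely many zeros in the critical strip, and one expects these zeros to belong to that form alone: away from the central point, the normalized $L$-functions of two distinct newforms should never vanish together. This is open, and the known results only count zeros that are \emph{not} shared (see, e.g., \cite{BP}). The same problem arises for $p$-adic $L$-functions of positive slope, whose zeros accumulate at the boundary of weight space. In this paper we reduce it to a question about the transcendence of Fontaine's periods, and answer that question.

Fix an odd prime $p$ and an embedding $\overline{\QQ}\subseteq\Cp$. A \emph{refined newform} $(f,\alpha)$ is a cuspidal newform $f$ of weight $k\geq 2$, character $\varepsilon$ and level prime to $p$, together with a root $\alpha$ of $Y^2-a_p(f)Y+\varepsilon(p)p^{k-1}$. We write $\beta$ for the other root. The refinement is \emph{critical} if $v_p(\alpha)=k-1$ and the Galois representation of $f$ is locally a sum of two characters at $p$, and \emph{non-critical} otherwise. Attached to $(f,\alpha)$ is a distribution $\mu_{f,\alpha}$ on $\ZZ_p^\times$. It is due to Amice--V\'elu and Vi\v{s}ik \cite{AV,Vi} if $v_p(\alpha)<k-1$, and if $v_p(\alpha)=k-1$ we use that of Kato and Perrin-Riou \cite{Ka,LZ}. Put $\lambda(a)=p^{-1}\log a$. For a continuous character $\chi:\ZZ_p^\times\to\overline{\QQ}_p^\times$, the function
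\[ L(f,\alpha,\chi;z)=\int_{\ZZ_p^\times}\chi(a)z^{\lambda(a)}\,d\mu_{f,\alpha}(a) \]
is analytic on the disc $|z-1|<1$. The powers of the Teichm\"uller character give the usual branches of the $p$-adic $L$-function, and the other $\chi$ give their translates.

If $\alpha$ is a unit, this function is bounded and has finitely many zeros. If not, it is expected to have infinitely many, and this is known in many cases \cite{Po,Bel,LZ}. Greenberg \cite{Gr} conjectured that the two functions attached to a supersingular elliptic curve share only finitely many zeros. This was proved by Pollack when $a_p=0$ and by Sprung in general.

\begin{theorem}[{\cite[Corollary 5.12]{Po}, \cite[\S3]{Sp}}]\label{thm.greenberg}
If $f$ has weight two and $a_p(f)$ is not a unit, then $L(f,\alpha,\chi;z)$ and $L(f,\beta,\chi;z)$ have finitely many common zeros.
\end{theorem}

Theorem \ref{thm.greenberg} concerns a single form. Its proof writes the pair of functions as a vector of bounded functions times a matrix whose determinant has known zeros. For two different forms no such matrix is available.

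\subsection{Common zeros}

Let $\Lambda$ be the ring of power series in $z-1$ with bounded coefficients in a sufficiently large finite extension of $\QQ_p$. Our main result is:

\begin{maintheorem}\label{main.zeros}
Let $(f,\alpha)$ and $(f',\alpha')$ be non-critical refined newforms of weights $k$ and $k'$, and let $L=L(f,\alpha,\chi;z)$ and $L'=L(f',\alpha',\chi';z)$.
\begin{enumerate}
\item If $(k,\alpha/\beta)\neq(k',\alpha'/\beta')$, then $L$ and $L'$ have finitely many common zeros.
\item If $(k,\alpha/\beta)=(k',\alpha'/\beta')$ and $\chi=\chi'$ on $1+p\ZZ_p$, then either $L$ and $L'$ have finitely many common zeros, or $L/L'\in\Frac\Lambda$.
\end{enumerate}
\end{maintheorem}

Thus the zero sets of two branches are either almost disjoint or almost equal. Moreover, any infinite set of zeros determines $k$ and $a_p(f)^2/\varepsilon(p)$.

\begin{example}
The $p$-adic $L$-function of an elliptic curve that is supersingular at $p$ shares finitely many zeros with that of any non-critical refined newform of weight $k>2$, however the two are translated. Taking instead $f'=f$ and $\alpha'=\beta\neq\pm\alpha$, we find that the conclusion of Theorem \ref{thm.greenberg} survives translating one of the two functions.
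\end{example}

\begin{remark}
Critical refinements must be excluded, since their $p$-adic $L$-functions vanish at all characters of finite order \cite[\S1.1]{LZ}. The second alternative in (2) occurs when $L=L'$. We do not decide whether it can occur for $f\neq f'$.
\end{remark}

\begin{remark}
Theorem \ref{thm.higher} gives a version for crystalline representations of any dimension.
\end{remark}

\subsection{Transcendence away from infinity}

Let $W$ be a crystalline representation of $\mathrm{Gal}(\overline{\QQ}_p/\QQ_p)$ over $\QQ_p$, and let $G$ be the Zariski closure of the image of inertia. The entries of the period matrix $c$ of $W$ are functions on the covering space of the Fargues--Fontaine curve. More precisely, let $C/\QQ_p$ be complete and algebraically closed. Each continuous embedding $\iota:\Cp^\flat\to C^\flat$ gives an evaluation map $\theta_\iota$ with values in $C$, and $\iota$ lies over the point $\infty$ exactly when $\theta_\iota$ kills the cyclotomic period $t$. We call a closed subfield $K\subseteq C$ \emph{discrete} if it is discretely valued with algebraically closed residue field.

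\begin{maintheorem}\label{main.transcendence}
If $\theta_\iota(t)\neq0$, then the entries of $\theta_\iota(c)$ generate a field of transcendence degree at least $\dim G-1$ over any discrete subfield of $C$.
\end{maintheorem}

The bound is sharp: for $W=\QQ_p(1)$ one can arrange that $\theta_\iota(t)=\log(1+p)$. Theorem \ref{main.transcendence} says that two independent algebraic conditions on the periods never hold at the same point. In this form it resembles Shapiro's conjecture \cite{Sh} on the common zeros of exponential polynomials.

The link with Theorem \ref{main.zeros} is a limit formula, Theorem \ref{thm.limit}. A sequence $z_n$ tending to the boundary of the disc determines an embedding $\iota$ and a discrete field $K$. The normalized values $L(z_n)$ then converge to a $K$-linear combination of the entries of $\theta_\iota(c)$, so infinitely many common zeros impose two conditions on the periods of $f$ and $f'$. The residue field of $K$ is as large as $\Cp^\flat$, which is why Theorem \ref{main.transcendence} is needed over arbitrary discrete fields.

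\subsection{Related work}

The zeros of a single $p$-adic $L$-function of positive slope were studied in \cite{Po,PS,Bel,LZ}. We use the description of these functions by Wach modules due to Lei, Loeffler and Zerbes \cite{LLZ1,LLZ2}. The Riemann sums of \S\ref{ss.push} are a variant of Colmez's direct image of a $(\varphi,\Gamma)$-module under a local diffeomorphism \cite[Chapter V]{Co}, applied to the logarithm. The device of finding a tilt inside an ultrapower appears in work of Jahnke and Kartas \cite{JK}.

At $\infty$, the transcendence of periods follows from the Galois action. This goes back to Serre \cite{Se} for Hodge--Tate periods. Howe and Klevdal \cite[\S5]{HK} use the identity $\sigma(c)=c\rho(\sigma)$ and the openness of the image of inertia to show that $c$, as a matrix over $B_{\mathrm{dR}}$, is a generic point of the period torsor. We need the same two facts. Away from $\infty$, however, the Galois group moves the point of evaluation, so the relations among the values are not Galois stable. We use the orbit of the point as a supply of zeros for an auxiliary polynomial, in the manner of Schneider's method.

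\subsection{Outline}

In \S\ref{s.prelim} we collect the results that we quote. In \S\ref{s.transcendence} we prove Theorem \ref{main.transcendence}, and in \S\ref{s.boundary} we prove the limit formula. These two sections are independent of each other. In \S\ref{s.zeros} we combine them to prove Theorem \ref{main.zeros}. The case $a_p(f)=a_p(f')=0$ with $k\neq k'$ needs a separate argument, given in \S\ref{ss.tracezero}.

\subsection{Notation}

We normalize $|p|=1/p$ and $v_p(p)=1$. We write $\fG=\mathrm{Gal}(\overline{\QQ}_p/\QQ_p)$, $\fI$ for its inertia subgroup, and $\Qbr=W(\Fbar)[1/p]$. The cyclotomic character has Hodge--Tate weight $1$. The coefficient field $E\subseteq\Cp$ is finite over $\QQ_p$, with ring of integers $\calO$ and uniformizer $\varpi$, and we enlarge it freely. Thus $\Lambda=\calO[[z-1]][1/p]$.

\section{Preliminaries}\label{s.prelim}

\subsection{Period rings and their points}\label{ss.points}

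We refer to \cite[Chapters 1--2]{FF}. Let $F$ be a complete algebraically closed valued field of characteristic $p$. For $r>0$, the formula $\|\sum p^n[y_n]\|_r=\max_n p^{-n}|y_n|^r$ defines a multiplicative norm on $W(\calO_F)[1/p]$, which is non-increasing in $r$. Let $B_r^+(F)$ be the completion. If $a\in F$ and $|a|=1/p$, then $W(\calO_F)/(p-[a])$ is the valuation ring of an untilt of $F$, and the quotient map is bounded by $\|\cdot\|_1$.

Put $\Ainf=W(\calO_{\Cp^\flat})$, $\tilde{A}=W(\Cp^\flat)$ and $B^+=\varprojlim_{r\to0}B^+_r(\Cp^\flat)=\bigcap_n\varphi^n(B^+_{\mathrm{crys}})$. Fix $\epsilon=(1,\zeta_p,\ldots)\in\Cp^\flat$, and let $X=[\epsilon]-1$ and $t=\log[\epsilon]$.

\begin{definition}
A \emph{point} is a continuous embedding $\iota:\Cp^\flat\to C^\flat$, where $C/\QQ_p$ is complete and algebraically closed.
\end{definition}

For a point $\iota$ there is an $r(\iota)>0$ with $|\iota(y)|=|y|^{r(\iota)}$. Let $\theta_C:W(\calO_{C^\flat})\to\calO_C$ be Fontaine's map. Then $\theta_\iota=\theta_C\circ W(\iota)$ is bounded by $\|\cdot\|_{r(\iota)}$, so it extends to $B^+$.

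Suppose that $\theta_\iota(t)=\log\iota(\epsilon)^\sharp$ vanishes. Then $\iota(\epsilon^{p^{j-1}})^\sharp$ is a primitive $p$th root of unity for some $j\in\ZZ$, so $\theta_\iota\circ\varphi^j$ kills the kernel of $\theta=\theta_{\Cp}$. Hence
\begin{equation}\label{eq.infinity}
\theta_\iota\circ\varphi^j=e\circ\theta\quad\text{for a continuous embedding } e:\Cp\to C.
\end{equation}

A discrete subfield of $C$ is finite over a subfield $K_0=W(\kappa)[1/p]$ with $\kappa$ algebraically closed, and $K_0$ contains $\theta_\iota(\Qbr)$. We embed $\kappa$ in $\calO_{C^\flat}$ by Teichm\"uller representatives. Then $\theta_C$ restricts to the given inclusion of $W(\kappa)$ in $C$.

\subsection{Crystalline periods}\label{ss.periods}

Let $(W,\rho)$ be a crystalline representation of $\fG$, let $D=D_{\mathrm{crys}}(W)$, and let $G$ be the Zariski closure of $\rho(\fI)$. The comparison isomorphism
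\[ c:W\otimes B^+[1/t]\xrightarrow{\sim}D\otimes B^+[1/t] \]
maps $W$ into $D\otimes B^+$ if the Hodge--Tate weights are non-negative \cite[\S3]{Be02}. Choosing $\QQ_p$-bases, we view $c$ as a matrix, and then $\sigma(c)=c\rho(\sigma)$ for $\sigma\in\fG$. We use the following facts (\cite[Th\'eor\`eme 1]{Se}, \cite[\S5]{HK}).
\begin{enumerate}
\item The group $G$ is connected, and $\rho(\fI)$ is open in $G(\QQ_p)$.
\item The matrix $c$ is a point of a right $G$-torsor $\mathcal{T}\subseteq\mathrm{Isom}(W,D)_{\Qbr}$, namely the torsor of isomorphisms between the \'etale and crystalline fiber functors on the Tannakian category generated by $W|_\fI$.
\end{enumerate}

When we consider an $E$-linear representation $V$, our points come with an embedding $E\subseteq C$, and we extend $\theta_\iota$ to $B^+\otimes_{\QQ_p}E$ by linearity. We write $V_C=V\otimes_EC$, and $c_\iota:V_C\to D_C$ for the value of $c$. It is invertible if $\theta_\iota(t)\neq0$.

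\subsection{Wach modules}\label{ss.wach}

Let $S=\calO[[X]]$, let $\calO_\calE$ be the $p$-adic completion of $S[1/X]$, and let $\mathcal{R}^+\subseteq E[[X]]$ be the ring of analytic functions on the open unit disc. These rings carry the $\calO$-linear operators $\varphi(1+X)=(1+X)^p$ and $\sigma_a(1+X)=(1+X)^a$ for $a\in\ZZ_p^\times$, and the usual left inverse $\psi$ of $\varphi$. Each $b\in\mathcal{R}^+$ equals $\int(1+X)^s\,d\mu_b(s)$ for a unique locally analytic distribution $\mu_b$ on $\ZZ_p$.

Let $V$ be an $E$-linear crystalline representation with weights in $[0,h]$, let $T$ be a stable lattice, and let $\bD\subseteq\tilde{A}\otimes_{\ZZ_p}T$ be its $(\varphi,\Gamma)$-module. An $\calO_\calE$-basis of $\bD$ is a basis of $\tilde A\otimes T$ over $\tilde{A}\otimes\calO$. The Wach module $\bN\subseteq\bD$ is functorial in $T$ and has the following properties (\cite[\S\S II--III]{Be04}, \cite[\S1.3]{LLZ2}).
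\begin{enumerate}
\item It is a free $S$-module, stable under the $\sigma_a$, and $\calO_\calE\otimes_S\bN=\bD$.
\item The module $X^h\bN$ is stable under $\varphi$ and is contained in $\Ainf\otimes T$.
\item We have $\bN\subseteq\varphi^*\bN=\bigoplus_{j=0}^{p-1}(1+X)^j\varphi(\bN)$.
\item The comparison isomorphism $c$ embeds $\bN$ in $\mathcal{R}^+\otimes_ED$.
\end{enumerate}
Put $\bM=(1+X)\varphi(\bN)$. It is stable under $1+p\ZZ_p$, and $(\varphi^*\bN)^{\psi=0}=\bigoplus_{\delta^{p-1}=1}\sigma_\delta\bM$. If we identify $\sigma_a$ with $z^{\lambda(a)}$, then $\bM[1/p]$ is a $\Lambda$-module of rank $\dim_EV$ by \cite[Theorem 3.5]{LLZ1}.

\begin{definition}
Let $\eta:D\to E$ be a non-zero linear form with $\eta\circ\varphi=\alpha^{-1}\eta$ for some $\alpha\in E^\times$. For $x\in\bM$, we put
\[ L_{x,\eta}(z)=\int_{1+p\ZZ_p}z^{\lambda(a)}\,d\mu_{\eta(x)}(a). \]
\end{definition}

The map $x\mapsto L_{x,\eta}$ is $\Lambda$-linear.

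\subsection{Modular forms}\label{ss.modular}

For a newform $f$ as in the introduction, let $V$ be the restriction to $\fG$ of the dual of Deligne's cohomological representation. It is crystalline with weights $0$ and $h=k-1$, and the eigenvalues of $\varphi$ on $D$ are $\alpha^{-1}$ and $\beta^{-1}$. By weak admissibility $\varphi$ is not scalar. So there is, up to scaling, a unique $\eta_\alpha$ with $\eta_\alpha\circ\varphi=\alpha^{-1}\eta_\alpha$.

\begin{proposition}\label{prop.kato}
Given $\chi$, let $u=\chi(\exp p)$. There is an $x\in\bM$ such that, for each non-critical refinement $\alpha$ of $f$, the function $L(f,\alpha,\chi;z)$ is a non-zero constant multiple of $L_{x,\eta_\alpha}(uz)$. This function is not identically zero.
\end{proposition}

\begin{proof}
By \cite[Theorem A.3]{Be03}, Kato's zeta element gives $\mathbf{z}\in\bN[1/p]^{\psi=1}$. Up to scalars, $\mu_{f,\alpha}$ is the distribution attached to $\eta_\alpha((1-\varphi)\mathbf{z})$. For $v_p(\alpha)<h$ this is \cite[Theorem 16.6]{Ka} in the form given in \cite{LLZ1,LLZ2}, and for $v_p(\alpha)=h$ it is the definition \cite[\S1.2]{LZ}. After scaling, write $(1-\varphi)\mathbf{z}=\sum\sigma_\delta x_\delta$ with $x_\delta\in\bM$, and take $x=\sum\chi(\delta)x_\delta$. Non-vanishing follows from the interpolation formula \cite[\S1.1]{LZ} and the non-vanishing of almost all twisted $L$-values at $s=k-1$. The latter is \cite{Ro} for $k=2$, and follows from \cite{JS} or the Euler product for $k\geq3$.
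\end{proof}

\section{Transcendence}\label{s.transcendence}

In this section we prove Theorem \ref{main.transcendence}. Fix $W$, a point $\iota$ with $\theta_\iota(t)\neq0$, and a discrete subfield, which we may take to be $K_0=W(\kappa)[1/p]$. Let $Z$ be the Zariski closure over $K_0$ of $c_\iota=\theta_\iota(c)$ in the space of matrices. We must show that $\dim Z\geq\dim G-1$. We do so by bounding a polynomial from above and from below on the set $c_\iota\rho(\fI)$.

\subsection{A Schwarz lemma along Galois orbits}

\begin{lemma}\label{lem.schwarz}
Let $F$ be as in \S\ref{ss.points}. Let $\theta_1,\ldots,\theta_N$ be the quotient maps by distinct ideals $(p-[a_i])$ of $W(\calO_F)$, with $|a_i|=1/p$. If $b\in B^+_{1/2}(F)$ is killed by every $\theta_i$, then $\|b\|_1\leq p^{-N/2}\|b\|_{1/2}$.
\end{lemma}

\begin{proof}
Let $\xi_i=p-[a_i]$. The ideal $\xi_iB^+_{1/2}(F)$ is closed, as the norm is multiplicative. We claim that it is the kernel of $\theta_i$. An element of the kernel is a limit of $b_n\in W(\calO_F)[1/p]$ with $\theta_i(b_n)\to0$. Write $\theta_i(b_n)=\theta_i([y_n])$ with $y_n\to0$. Then $b_n-[y_n]$ is divisible by $\xi_i$ and has the same limit, which proves the claim.

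Since $\theta_j(\xi_i)\neq0$ for $i\neq j$, we obtain $b=\xi_1\cdots\xi_Nb'$. The result follows from $\|\xi_i\|_1=p^{-1}$, $\|\xi_i\|_{1/2}=p^{-1/2}$ and $\|b'\|_1\leq\|b'\|_{1/2}$.
\end{proof}

The next lemma lets inertia move the point while fixing $K_0$.

\begin{lemma}\label{lem.conjugates}
Let $\sigma_0,\ldots,\sigma_N\in\fI$. There are a complete algebraically closed extension $F/C^\flat$ and isometric embeddings $\tau_i:C^\flat\to F$ that fix $\kappa$ and satisfy $\tau_i\circ\iota\circ\sigma_i=\iota$.
\end{lemma}

\begin{proof}
If $a_j\in\kappa$ are linearly independent over $\Fbar$ and $y_j\in\Cp^\flat$, then $|\sum a_j\iota(y_j)|=\max|\iota(y_j)|$. To see this, divide by the largest $y_j$ and reduce, noting that $\Cp^\flat$ has residue field $\Fbar$. Thus $\kappa\otimes_{\Fbar}\Cp^\flat$ embeds in $C^\flat$, and $1\otimes\sigma_i^{-1}$ is an isometric automorphism of its fraction field. Any two valued extensions of a valued field embed in a common one, so these finitely many automorphisms extend to embeddings of $C^\flat$ in some $F$.
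\end{proof}

\begin{proposition}\label{prop.upper}
There is a constant $A$ with the following property. Let $Q$ be a polynomial over $W(\kappa)$ in the matrix entries, of degree at most $n$. If $Q$ vanishes on $N$ distinct translates $Z\rho(\sigma_1),\ldots,Z\rho(\sigma_N)$ with $\sigma_i\in\fI$, then
\[ |Q(c_\iota g)|\leq A^np^{-N/2}\quad\text{for all } g\in\rho(\fI). \]
\end{proposition}

\begin{proof}
Write $g=\rho(\sigma_0)$ and apply Lemma \ref{lem.conjugates}. Let $p^\flat\in C^\flat$ satisfy $(p^\flat)^\sharp=p$, and let $\theta_i$ be the quotient map of $W(\calO_F)$ by $p-[\tau_i(p^\flat)]$. Then $\theta_i\circ W(\tau_i)=e_i\circ\theta_C$ for an isometric embedding $e_i$ of $C$.

Choose $h\geq 0$ such that $t^hc$ has entries in $B^+$, and map $B^+$ to $B^+_{1/2}(F)$ by $W(\iota)$. For a polynomial $P$ over $W(\kappa)$ of degree at most $n$, put $b_P=t^{hn}P(c)\in B^+_{1/2}(F)$. Then $\|b_P\|_{1/2}\leq A_0^n$, with $A_0$ depending only on $W$, $h$ and $\iota$. The identities $\iota=\tau_i\iota\sigma_i$ and $\sigma_i(c)=c\rho(\sigma_i)$ give
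\[ |\theta_i(b_P)|=|\theta_\iota(t)|^{hn}\,|P(c_\iota\rho(\sigma_i))|. \]
In particular, $\theta_i(b_P)=0$ exactly when $P$ vanishes on $Z\rho(\sigma_i)$. As this holds in all degrees, $\theta_1,\ldots,\theta_N$ have distinct kernels. They all kill $b_Q$, so Lemma \ref{lem.schwarz} gives $|\theta_0(b_Q)|\leq\|b_Q\|_1\leq A_0^np^{-N/2}$.
\end{proof}

\subsection{A polynomial inequality}

\begin{lemma}\label{lem.lower}
Let $\phi=(\phi_1,\ldots,\phi_d)$ be power series over $C$ in $s=(s_1,\ldots,s_d)$ that converge on a neighborhood $\Omega$ of $0$ in $\QQ_p^d$ and have invertible Jacobian $J$ at $0$. There is an $a>0$ such that every $Q\in C[Y_1,\ldots,Y_d]$ of degree at most $n$ and Gauss norm $1$ satisfies $\sup_{s\in\Omega}|Q(\phi(s))|\geq a^n$.
\end{lemma}

\begin{proof}
A fixed invertible affine substitution changes the Gauss norm of $Q$ by a factor at most exponential in $n$. So we may replace $\phi(s)$ by $p^{-m}J^{-1}(\phi(p^ms)-\phi(0))$. Write $|\cdot|_R$ for the Gauss norm of radius $R$. For $m$ large, $\Omega\supseteq\ZZ_p^d$ and $|\phi_i-s_i|_R<R$ for $R\in\{1,p\}$. Then $P=Q\circ\phi$ satisfies $|P|_1=|Q|_1=1$ and $|P|_p=|Q|_p\leq p^n$.

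The falling factorials $\nu!\binom{s}{\nu}$, for $\nu\in\ZZ_{\geq0}^d$, form an orthogonal basis for both norms, and have norm $R^{|\nu|}$. Write $P=\sum b_\nu\,\nu!\binom{s}{\nu}$. Some $\nu$ has $|b_\nu|=1$, and then $|\nu|\leq n$. Now $\nu!b_\nu$ is an iterated finite difference of $P$ at $0$, so $\sup_{\ZZ_p^d}|P|\geq|\nu!|\geq p^{-n}$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main.transcendence}]
Let $d=\dim G$ and let $\Xi_1,\ldots,\Xi_d$ be a basis of $\operatorname{Lie}G$. For small $s\in\QQ_p^d$, the matrix $g(s)=\exp(\sum s_j\Xi_j)$ lies in $\rho(\fI)$. Since $c_\iota$ is invertible, there is a projection $\pr$ onto $d$ of the matrix entries such that $\phi(s)=\pr(c_\iota g(s))$ has invertible Jacobian at $0$.

Suppose that $\dim Z\leq d-2$. The stabilizer of $Z$ in $\rho(\fI)$ is closed. It is not open, since otherwise a non-zero polynomial vanishing on $\pr(Z)$ would contradict Lemma \ref{lem.lower}. So $Z$ has infinitely many distinct translates under $\rho(\fI)$.

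There is a $\delta$ such that, for $n\geq1$, the polynomials of degree at most $n$ restrict to a space of dimension at most $\delta n^{d-2}$ on $Z$. The same holds on each translate, because translation is linear. Let $N=\lfloor n^2/(\delta\,d!)\rfloor$, so that $N\delta n^{d-2}<\binom{n+d}{d}$. There is then a $Q\in K_0[Y_1,\ldots,Y_d]$ of degree at most $n$ and Gauss norm $1$ such that $Q\circ\pr$ vanishes on $N$ distinct translates. Proposition \ref{prop.upper} and Lemma \ref{lem.lower} give $a^n\leq A^np^{-N/2}$, which is false for large $n$.
\end{proof}

We will apply the theorem in the following form.

\begin{corollary}\label{cor.codim}
Let $V$ be an $E$-linear crystalline representation, and let $G$ be the Zariski closure of the image of $\fI$ in $\GL_E(V)$. Suppose that $\theta_\iota(t)\neq0$, that $K\supseteq E$ is discrete, and that $c_\iota$ lies on a closed subvariety $Y\subseteq\Hom_E(V,D)_K$. Then $\{g\in G_C: c_\iota g\in Y_C\}$ has codimension at most one in $G_C$.
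\end{corollary}

\begin{proof}
Let $\tilde{G}$, $\tilde{c}_\iota$, $\mathcal{T}$ and $Z$ be attached to the $\QQ_p$-linear representation underlying $V$, with the closure $Z$ now taken in $\mathcal{T}_K$. By Theorem \ref{main.transcendence}, $\tilde{c}_\iota^{-1}Z_C$ has codimension at most one in $\tilde{G}_C$. The points of $\mathcal{T}$ are $E$-linear, so there is a map $\mathcal{T}_K\to\Hom_E(V,D)_K$, compatible with the surjection $\tilde{G}_E\to G$. It sends $\tilde{c}_\iota$ to $c_\iota$, and hence $Z$ into $Y$. So the set in question contains the image of $\tilde{c}_\iota^{-1}Z_C$ in $G_C$.
\end{proof}

\section{The boundary of weight space}\label{s.boundary}

We keep the notation of \S\ref{ss.wach}, fix $u\in1+\varpi\calO$, and put $\chi(a)=u^{\lambda(a)}$. For $z$ near the boundary, the character $a\mapsto z^{\lambda(a)}$ is nearly additive on small cosets. We use this to compare $L_{x,\eta}$ with the values of elements of $\bN$.

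\subsection{Direct image under the logarithm}\label{ss.push}

The weak topology on $\tilde{A}\otimes T$ is defined by the $\Ainf\otimes\calO$-submodules
\[ \calW_s=(p^s\tilde{A}+[\epsilon-1]^s\Ainf)\otimes T,\qquad s\geq1, \]
and $\varphi(\calW_s)\subseteq\calW_s$. For this topology $\tilde{A}\otimes T$ is complete, $\bD$ is closed, and $\bN$ is compact.

Put $b_{m,j}=1+p^{m+1}j$ for $0\leq j<p$. Let $\calS_0=\{1\}$ and $\calS_{m+1}=\{ab_{m,j}:a\in\calS_m,\ 0\leq j<p\}$, so that $\lambda(\calS_m)$ is a set of representatives for $\ZZ_p/p^m$. Every $x\in\bM$ can be written as
\begin{equation}\label{eq.decompose}
x=\sum_{a\in\calS_m}\sigma_a\big((1+X)\varphi^{m+1}(x_{m,a})\big),\qquad x_{m,a}\in\bN.
\end{equation}
For $m=0$ this is the definition of $\bM$. To pass from $m$ to $m+1$, write $x_{m,a}=\sum_j(1+X)^j\varphi(n_{a,j})$ with $n_{a,j}\in\bN$, and set $x_{m+1,ab_{m,j}}=\sigma_{b_{m,j}}^{-1}n_{a,j}$. Now define
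\[ y_m(x)=\sum_{a\in\calS_m}\chi(a)(1+X)^{\lambda(a)}\varphi^m(x_{m,a})\in\bD. \]

\begin{lemma}\label{lem.push}
The limit $y(x)=\lim_my_m(x)$ exists in $\bD$. It is $\calO$-linear in $x$ and functorial in $T$. Moreover:
\begin{enumerate}
\item For each $s$ and all large $m$, we have $y(x)-y_m(x)\in\varphi^m(\calW_s)$ for every $x\in\bM$.
\item The map $y$ is injective, and its image spans $\bD$ over $\calO_\calE$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\lambda(b_{m,j})=p^mj+p^{m+1}e_{m,j}$ with $e_{m,j}\in p^m\ZZ_p$. Therefore
\[ y_{m+1}(x)-y_m(x)=\sum_{a,j}\chi(a)(1+X)^{\lambda(a)+p^mj}\varphi^{m+1}\big(\Delta_{m,j}(n_{a,j})\big), \]
where $\Delta_{m,j}=\chi(b_{m,j})(1+X)^{e_{m,j}}\sigma_{b_{m,j}}^{-1}-1$. These operators tend to zero uniformly on the compact module $\bN$. So for large $m$ the difference lies in $\varphi^{m+1}(\calW_s)$. This gives convergence and (1). Linearity and functoriality are clear from the construction.

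For (2), use bars for reduction modulo $\varpi$. The intersection of $\overline{\bD}$ with $\calO_{\Cp^\flat}\otimes\overline{T}$ is a lattice, so it is commensurable with $\overline{\bN}$. By (1) and the inclusion $\bN\subseteq(\varphi^m)^*\bN$, for all large $m$ and every $x$ we have
\begin{equation}\label{eq.modp}
\overline{y}(x)-\overline{y}_m(x)\in X^{(h+1)p^m}\overline{\bN}\subseteq\bigoplus_{a\in\calS_m}(1+X)^{\lambda(a)}\varphi^m(X^{h+1}\overline{\bN}).
\end{equation}
Suppose $\overline{y}(x)=0$. As $\overline{\bD}=\bigoplus_a(1+X)^{\lambda(a)}\varphi^m(\overline{\bD})$, we get $\overline{x}_{m,a}\in X^{h+1}\overline{\bN}$. Since $X^h\bN$ is $\varphi$-stable, \eqref{eq.decompose} gives $\overline{x}\in X^{p^{m+1}}\overline{\bN}$ for all large $m$. Thus $x\in\varpi\bM$, and injectivity follows.

Finally, let $n$ run over a basis of $X^h\bN$. Then $x=(1+X)\varphi^{m+1}(n)$ lies in $\bM$ and has $y_m(x)=\varphi^m(n)$. By \eqref{eq.modp}, for $m$ large the elements $\overline{y}(x)$ form a basis of the lattice $(\varphi^m)^*(X^h\overline{\bN})$. So the $y(x)$ span $\bD$.
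\end{proof}

\subsection{The limit formula}\label{ss.limit}

Let $z_n\in\Cp$ satisfy $|z_n-1|<1$ and $|z_n-1|\to1$. After discarding finitely many terms, there are integers $m_n\to\infty$ such that
\[ w_n=z_n^{p^{m_n}}\quad\text{satisfies}\quad p^{-2}<v_p(w_n-1)\leq p^{-1}. \]
Since $\Cp^\flat$ is the completed algebraic closure of $\mathbb{F}_p((\epsilon-1))$, there are points $\iota_n:\Cp^\flat\to\Cp^\flat$ with $\iota_n(\epsilon^{1/p^{m_n}})^\sharp=z_n$. The numbers $r(\iota_n)$ stay in a compact subset of $(0,\infty)$.

Fix a non-principal ultrafilter on the indices $n$. Let $C$ be the ring of bounded sequences in $\Cp$ modulo those that tend to zero along the ultrafilter, and write $\langle a_n\rangle$ for the class of $(a_n)$. Then $C$ is a complete algebraically closed field, which contains $E$ diagonally. Let $\mathcal{B}$ be the ring of bounded sequences in $\Cp^\flat$, and define $\pi:\mathcal{B}\to C^\flat$ by
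\[ \pi\big((y_n)_n\big)=\big(\langle y_n^\sharp\rangle,\langle(y_n^{1/p})^\sharp\rangle,\ldots\big). \]
This is a ring homomorphism, because the limit that defines addition in a tilt is uniform on bounded sets. We obtain two embeddings of $\Cp^\flat$ in $C^\flat$:
\[ \iota(y)=\pi\big((\iota_n(y))_n\big),\qquad\jmath(y)=\pi\big((\iota_n(y^{1/p^{m_n}}))_n\big). \]
The first is a point. The second satisfies $|\jmath(y)|=1$ for all $y\neq0$, so $\theta_\jmath=\theta_C\circ W(\jmath)$ is defined on all of $\tilde{A}$. It identifies $\tilde{A}[1/p]$ with a discrete subfield $K_0\subseteq C$. Put $K=EK_0$ and
\[ v(x)=\theta_\jmath(y(x))\in V_K\qquad(x\in\bM). \]
The map $\theta_\jmath$ is injective on $\calO_\calE$ and takes a basis of $\bD$ to a basis of $V_K$. By Lemma \ref{lem.push}, \emph{$v(x)\neq0$ for $x\neq0$, and the vectors $v(x)$ span $V_K$}. Note that $C$, $\iota$ and $K$ do not depend on $V$ or $u$.

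\begin{theorem}\label{thm.limit}
For $x\in\bM$, the sequence $\alpha^{m_n+1}L_{x,\eta}(uz_n)$ is bounded, and
\[ \big\langle\alpha^{m_n+1}L_{x,\eta}(uz_n)\big\rangle=\eta\big(c_\iota(v(x))\big). \]
\end{theorem}

\begin{proof}
Write $m=m_n$. By \eqref{eq.decompose},
\[ \alpha^{m+1}L_{x,\eta}(uz_n)=\sum_{a\in\calS_m}\chi(a)z_n^{\lambda(a)}\int_{\ZZ_p}w_n^s\,g_n(s)\,d\mu_{\eta(x_{m,a})}(s), \]
where $g_n(s)=\chi(1+p^{m+1}s)w_n^{e(s)}$ and $e(s)=p^{-m}\lambda(1+p^{m+1}s)-s\in p^m\ZZ_p\langle s\rangle$. The numbers $\log w_n$ are bounded, so $g_n\to1$ in the Tate algebra $\Cp\langle s\rangle$. The functions $w_n^s$ are bounded in the Banach space of functions analytic on the cosets of $p^2\ZZ_p$. Since $\bN$ is finitely generated over $S$, the distributions coming from $\eta(\bN)$ are uniformly bounded on this space. Hence the sequence is bounded, and it differs by a null sequence from
\[ \Sigma_n=\sum_{a\in\calS_m}\chi(a)z_n^{\lambda(a)}\,\eta(x_{m,a})\big|_{X=w_n-1}. \]

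Consider the element
\[ b_n=X^h\varphi^{-m}(y_m(x))=\sum_{a\in\calS_m}\chi(a)[\epsilon^{\lambda(a)/p^m}]X^hx_{m,a}\in\Ainf\otimes T. \]
By the choice of $\iota_n$, we have $(w_n-1)^h\Sigma_n=\eta(c_{\iota_n}(\theta_{\iota_n}(b_n)))$. We now pass to the limit in each term of this identity.

For any sequence $(a_n)$ in $\Ainf$, the Teichm\"uller expansion shows that
\[ \langle\theta_{\iota_n}(a_n)\rangle=\theta_C\circ W(\pi)\big((W(\iota_n)a_n)_n\big). \]
Taking constant sequences and using continuity, we get $\langle\theta_{\iota_n}(b)\rangle=\theta_\iota(b)$ for all $b\in B^+$. Thus $\langle c_{\iota_n}\rangle=c_\iota$ and $\langle w_n-1\rangle=\theta_\iota(X)\neq0$.

By Lemma \ref{lem.push}(1), $b_n-X^h\varphi^{-m_n}(y(x))$ tends to zero weakly. That is, in a $\ZZ_p$-basis of $T$, each of its Witt coordinates tends to zero. So the sequence of its images under $W(\iota_n)$ lies in $W(\mathcal{B})\otimes T$ and is killed by $W(\pi)$. Therefore
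\[ W(\pi)\big((W(\iota_n)b_n)_n\big)=W(\iota)(X)^h\cdot W(\jmath)(y(x)), \]
and $\langle\theta_{\iota_n}(b_n)\rangle=\theta_\iota(X)^hv(x)$. Dividing by $\theta_\iota(X)^h$ completes the proof.
\end{proof}

\section{Common zeros}\label{s.zeros}

In this section we prove Theorem \ref{main.zeros}. A non-zero bounded function has finitely many zeros, so until \S\ref{ss.higher} all refinements are non-critical \emph{of positive slope}. For such a refinement we write $\eta=\eta_\alpha$, and for a point $\iota$ we write $\ell=\eta\circ c_\iota:V_C\to C$.

\subsection{Special lines}

If the line $\Fil^0D$ were $\varphi$-stable, weak admissibility would force $V$ to be a sum of two characters, and $\alpha$ would be critical. So it is not $\varphi$-stable, and in particular $\eta(\Fil^0D)\neq0$. The line $\ker\eta$ therefore has Hodge number $-h$ and Newton number $-v_p(\beta)>-h$, so it is not weakly admissible.

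Call a line in $V_C$ \emph{special} if it is stable under the linear action of $\fI$. The weights of $V$ are distinct, so there are at most two special lines. We may assume that they are defined over $E$.

\begin{lemma}\label{lem.kernel}
For every point $\iota$, the form $\ell$ is non-zero. Moreover:
\begin{enumerate}
\item If $\theta_\iota(t)\neq0$, then $\ker\ell$ is not special.
\item If $\theta_\iota(t)=0$ and $\ker\ell$ is defined over $EK_0$, for a discrete subfield $K_0=W(\kappa)[1/p]$, then $\ker\ell$ is special.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\theta_\iota(t)\neq0$. Then $c_\iota$ is invertible, so $\ell\neq0$. Assume that $\ker\ell=V_{1,C}$ for an $\fI$-stable line $V_1\subseteq V$, and let $D_1\subseteq D\otimes\Qbr$ be the filtered $\varphi$-module of $V_1$. As $c_\iota(V_{1,C})=(\ker\eta)_C$, the modules $D_1$ and $\ker\eta\otimes\Qbr$ agree over one factor of $E\otimes\Qbr$. Both are stable under $\varphi$, which permutes the factors transitively, so they are equal. Then $\ker\eta$ is weakly admissible, a contradiction.

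Suppose $\theta_\iota(t)=0$. Since $\varphi(\eta\circ c)=\alpha\,\eta\circ c$, by \eqref{eq.infinity} we may assume that $\Cp\subseteq C$ and $\theta_\iota=\theta$. The image of $c_\iota$ is then $\Fil^0D_C$, because $c(V\otimes B^+_{\mathrm{dR}})=\Fil^0(D\otimes B_{\mathrm{dR}})$ and $\Fil^1D=0$. So $\ell\neq0$. Write a non-zero vector in $\ker\ell$ as $\sum a_iv_i$, where the $v_i$ are non-zero and defined over $E\Qbr$, and the $a_i\in W(\kappa)$ have reductions that are linearly independent over $\Fbar$. The $a_i$ are linearly independent over $\Cp$, so $\ell(v_1)=0$. For $\sigma$ in the open subgroup of $\fI$ that fixes $E$, we get $\ell(\rho(\sigma)v_1)=\sigma(\ell(v_1))=0$. This subgroup is Zariski dense in the connected group $G$, so $\ker\ell$ is special.
\end{proof}

\begin{lemma}\label{lem.monodromy}
Suppose $\alpha\neq-\beta$. Then the image of $G$ in $\PGL(V)$ is either the whole group or a Borel subgroup. If $x$ is as in Proposition \ref{prop.kato}, then $v(x)$ does not lie on a special line.
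\end{lemma}

\begin{proof}
If there is no special line, the image is connected and not solvable, so it is $\PGL(V)$. Suppose there are two. Then $\fG$ must exchange them, as $V$ is not split. So $V$ is isomorphic to its unramified quadratic twist, and $\alpha=-\beta$, which we have excluded.

If there is exactly one special line, it is stable under $\fG$. Since $\Fil^0D$ is not $\varphi$-stable, this line has weight $h$, and the quotient $V^-$ is unramified. The image of $G$ is connected, has one fixed point, and is not unipotent, so it is a Borel subgroup. The root $\beta$ is a unit, and $\eta_\beta$ factors through $D_{\mathrm{crys}}(V^-)$. By Proposition \ref{prop.kato}, $L_{x,\eta_\beta}\neq0$, so $x$ has non-zero image in the module $\bM$ of $V^-$. By functoriality, $v(x)$ has non-zero image in $V^-_K$.
\end{proof}

\subsection{The case of non-zero trace}

\begin{proposition}\label{prop.generic}
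Suppose $\alpha'\neq-\beta'$. If $L$ and $L'$ have infinitely many common zeros, then $(k,\alpha/\beta)=(k',\alpha'/\beta')$.
\end{proposition}

\begin{proof}
Since $L\neq0$, a sequence of distinct common zeros tends to the boundary. Proposition \ref{prop.kato} and Theorem \ref{thm.limit} give a point $\iota$, a discrete field $K=EK_0$, and non-zero vectors $v\in V_K$ and $v'\in V'_K$ with
\[ \ell(v)=\ell'(v')=0. \]
So $\ker\ell$ and $\ker\ell'$ are the lines $[v]$ and $[v']$. By Lemma \ref{lem.monodromy}, $[v']$ is not special. Lemma \ref{lem.kernel} shows first that $\theta_\iota(t)\neq0$, and then that $[v]$ is not special.

Let $H\subseteq\PGL(V)\times\PGL(V')$ be the Zariski closure of the image of $\fI$, with projections $H_1$ and $H_2$. Apply Corollary \ref{cor.codim} to $V\oplus V'$ and the subvariety $\{\gamma:\eta(\gamma v)=\eta'(\gamma v')=0\}$. It shows that the stabilizer of the pair $([v],[v'])$ has codimension at most one in $H_C$. The stabilizers of $[v]$ and of $[v']$ each have codimension exactly one, since $H$ is connected and fixes neither. So all three stabilizers have the same identity component.

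It follows that the identity component of $\ker(H\to H_2)$ fixes $[v]$. Being normal, it fixes every point of the infinite orbit of $[v]$, so it is trivial. The same holds for $\ker(H\to H_1)$. Thus $\operatorname{Lie}H$ is the graph of an isomorphism $\operatorname{Lie}H_1\cong\operatorname{Lie}H_2$, which is $\fG$-equivariant because $\fG$ normalizes $H$.

By Lemma \ref{lem.monodromy}, these Lie algebras are either both $\mathfrak{pgl}_2$ or both Borel subalgebras. In either case an isomorphism between them is induced by a unique isomorphism $\mathbb{P}(V)\cong\mathbb{P}(V')$, and by uniqueness this is $\fG$-equivariant. Hence $V'\cong V\otimes\nu$ for a character $\nu$, which is crystalline because it occurs in $\Hom(V,V')$. Comparing weights shows that $\nu$ is unramified and $k=k'$.

Identify $\mathbb{P}(V)$ with $\mathbb{P}(V')$, so that $H$ acts diagonally. Its orbits on pairs of distinct non-special points have dimension two, so $[v]=[v']$. Since $c'_\iota$ is the tensor product of $c_\iota$ with the period of $\nu$, we get $\ker\eta'=\ker\eta\otimes D_{\mathrm{crys}}(\nu)$. Therefore $\beta'/\beta=\alpha'/\alpha$.
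\end{proof}

\subsection{The case of trace zero}\label{ss.tracezero}

When $a_p(f)=a_p(f')=0$, the group $H$ has dimension one even if the weights differ, and Corollary \ref{cor.codim} gives nothing. We use Pollack's explicit formula instead.

In this subsection $X=z-1$, so that $\Lambda$ is a closed subring of the field $\calE=\calO_\calE[1/p]$. For $s\in\Frac\Lambda$, the value $|s(z)|$ tends to the norm of $s$ in $\calE$ as $|z-1|\to1$. Given finitely many $u_\nu\in1+\varpi\calO$ and $c_\nu\in\ZZ$ with $\sum c_\nu=0$, put
\begin{equation}\label{eq.qj}
q_j=\prod_\nu\big((u_\nu z)^{p^j}-1\big)^{c_\nu}=\prod_\nu\Big(1+\frac{(u_\nu^{p^j}-1)z^{p^j}}{z^{p^j}-1}\Big)^{c_\nu}.
\end{equation}
Then $q_j\to1$ in $\calE$, so the product $P_\infty=q_0\prod_{j\geq1}q_j^{2(-1)^j}$ converges there.

\begin{lemma}\label{lem.irrational}
If $\sum c_\nu(\log u_\nu)^r\neq0$ for some $r$, then $P_\infty\notin\Frac\Lambda$.
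\end{lemma}

\begin{proof}
Let $\partial=z\,d/dz$ and $g_j=\sum_\nu c_\nu/(u_\nu^{p^j}z-1)$. Then
\[ \partial\log P_\infty=g_0+2\sum_{j\geq1}(-p)^j\varphi^j(g_j). \]
We have $\psi(1/(az-1))=1/(a^pz-1)$ for $|a-1|<1$, so $\psi(g_j)=g_{j+1}$. Hence $\psi^n(\partial\log P_\infty)$ is a multiple of $g_n$ plus $2(-p)^nY_n$, where $Y_n=\sum_{j\geq1}(-p)^j\varphi^j(g_{n+j})$.

Suppose $P_\infty\in\Frac\Lambda$. By Weierstrass preparation, after enlarging $E$, the element $\partial\log P_\infty$ is congruent modulo $\Lambda$ to a finite linear combination of terms $1/(a_iz-1)$ with $|a_i-1|<1$. As $\psi$ preserves $\Lambda$, we get
\[ Y_n\cdot\prod_i(a_i^{p^n}z-1)\prod_\nu(u_\nu^{p^n}z-1)\in\Lambda. \]
The polynomial factor tends to a power of $X$. Take $r$ minimal. By Taylor's formula, $p^{-jr}g_j$ tends to a non-zero multiple $g$ of $\partial^r(1/X)$. So $p^{-nr}Y_n$ tends to $Y=\sum_{j\geq1}(-p^{r+1})^j\varphi^j(g)$, and $Y\in\Lambda[1/X]$.

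Now $Y=-p^{r+1}\varphi(g+Y)$. If $g+Y$ had a pole at $z=1$, then $Y$ would have a pole at $z=\zeta_p$. So $g+Y\in\Lambda$, hence $Y\in\Lambda$, hence $g\in\Lambda$. But $g$ has a pole at $z=1$.
\end{proof}

\begin{proposition}\label{prop.tracezero}
If $a_p(f)=a_p(f')=0$ and $k\neq k'$, then $L$ and $L'$ have finitely many common zeros.
\end{proposition}

\begin{proof}
Let $\Phi_j$ be the $p^j$th cyclotomic polynomial. Put $\log^+=\prod_{j\geq1}\Phi_{2j}/p$ and $\log^-=\prod_{j\geq1}\Phi_{2j-1}/p$, and let $R=\log^+/\log^-$. By \cite[Theorem 5.1 and Corollary 5.11]{Po}, there are non-zero $A^\pm\in\Lambda$ with
\[ L(z)=A^+(z)\prod_{i=0}^{h-1}\log^+(u_iz)+A^-(z)\prod_{i=0}^{h-1}\log^-(u_iz),\qquad u_i=u\exp(-pi), \]
and similarly for $L'$. Let $z_n$ be distinct common zeros. The two products have no common zero, so for large $n$
\begin{equation}\label{eq.ratio}
\prod_{i}R(u_iz_n)=-A^-(z_n)/A^+(z_n).
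\end{equation}
The absolute value of the right side tends to a non-zero constant.

Take $m_n$ and $w_n$ as in \S\ref{ss.limit}. We claim that $w_n$ stays away from the roots of unity. If not, a subsequence tends to a root of unity, necessarily of order $p^2$. Along it, the factors $\Phi_j(u_iz_n)$ with $j\leq m_n+1$ have bounded total valuation, the factor with $j=m_n+2$ tends to zero, and the later ones have valuation $1$. After fixing the parity of $m_n$, the left side of \eqref{eq.ratio} tends to $0$ or $\infty$, a contradiction. The claim gives $|z_n^{p^j}-1|\gg p^{-\max(0,j-m_n)}$. So by \eqref{eq.qj} there is a constant $A$ such that
\begin{equation}\label{eq.tail}
|q_j(z_n)-1|\leq Ap^{-\min(j,m_n)}\quad\text{for all large $j$ and $n$.}
\end{equation}

Consider
\[ P(z)=\prod_{i=0}^{h-1}R(u_iz)^{h'}\prod_{i=0}^{h'-1}R(u_i'z)^{-h}=\prod_\nu R(u_\nu z)^{c_\nu}, \]
where $\sum c_\nu=0$. By \eqref{eq.ratio} for $L$ and $L'$, there is an $s\in\Frac\Lambda$ with $P(z_n)=s(z_n)$ for large $n$. The partial products $P_J=\prod_{j=1}^{2J}(q_j/q_{j-1})^{(-1)^j}$ converge to $P$ at each $z_n$, and to $P_\infty$ in $\calE$. For fixed large $J$, \eqref{eq.tail} gives $|s(z_n)/P_J(z_n)-1|\leq Ap^{-2J}$ for all large $n$. So $s/P_J-1$ has norm at most $Ap^{-2J}$ in $\calE$, and hence $s=P_\infty$.

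The numbers $\log u_i$ are distinct, and so are the $\log u'_i$. Thus the sum of the $c_\nu$ with a given value of $\log u_\nu$ is $h'$, $-h$ or $h'-h$, and is never zero. By Vandermonde's determinant, the hypothesis of Lemma \ref{lem.irrational} holds. This contradicts $s=P_\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{main.zeros}}

Part (1) follows from Proposition \ref{prop.generic} if one of $a_p(f)$, $a_p(f')$ is non-zero, after exchanging the two forms if necessary. If both are zero, then $\alpha/\beta=\alpha'/\beta'=-1$, so $k\neq k'$ and Proposition \ref{prop.tracezero} applies.

For part (2), translate $z$ so that $u=u'=1$. The number $\alpha'/\alpha=\beta'/\beta$ is a unit, since its square is a root of unity. A filtered $\varphi$-module of our type in which $\Fil^0$ is not $\varphi$-stable is determined by $h$ and the eigenvalues of $\varphi$. So $V'$ is an unramified twist of $V$. Such a twist only multiplies $\varphi$ by a unit, both on $D$ and on $\bN$. We may therefore identify $\bM'$ with $\bM$ and $\eta'$ with $\eta$. Up to constants, $L=L_{x,\eta}$ and $L'=L_{x',\eta}$ for non-zero $x,x'\in\bM$.

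If $x$ and $x'$ are linearly dependent over $\Lambda$, then $L/L'\in\Frac\Lambda$. Suppose they are independent, and that $z_n$ is a sequence of distinct common zeros. As $\bM[1/p]$ has rank two, each $x''\in\bM$ is carried into $\Lambda x+\Lambda x'$ by a non-zero element of $\Lambda$. So $L_{x'',\eta}(z_n)=0$ for large $n$, and Theorem \ref{thm.limit} gives $\ell(v(x''))=0$. The vectors $v(x'')$ span $V_K$, so $\ell=0$. This contradicts Lemma \ref{lem.kernel}.\qed

\subsection{Beyond the two-dimensional case}\label{ss.higher}

The functions $L_{x,\eta}$ include the components of Perrin-Riou's regulator of any class in $\bN^{\psi=1}$. Since \S\ref{s.transcendence} and \S\ref{s.boundary} apply in every dimension, they give the following.

\begin{theorem}\label{thm.higher}
Let $V$ and $V'$ be $E$-linear crystalline representations with non-negative weights, and let $G$ be the Zariski closure of the image of $\fI$ in $\GL(V)\times\GL(V')$. Suppose that $G$ acts absolutely irreducibly on $V$, and that the identity component $G_0$ of $\ker(G\to\GL(V))$ acts absolutely irreducibly on $V'$. Let $\eta$ and $\eta'$ be eigenforms of $\varphi$ as in \S\ref{ss.wach}, with $\eta'(\Fil^0D')\neq0$. Then, for all non-zero $x\in\bM$ and $x'\in\bM'$ and all $u,u'\in1+\varpi\calO$, the functions $L_{x,\eta}(uz)$ and $L_{x',\eta'}(u'z)$ have finitely many common zeros.
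\end{theorem}

\begin{proof}
Otherwise some sequence of common zeros tends to the boundary, and Theorem \ref{thm.limit} gives non-zero $v\in V_K$ and $v'\in V'_K$ with $\ell(v)=\ell'(v')=0$.

Suppose $\theta_\iota(t)=0$. The proof of Lemma \ref{lem.kernel} shows that $\ell'\neq0$, and that $\ell'$ kills the $G$-orbit of a non-zero vector. This contradicts the irreducibility of $V'$.

So $\theta_\iota(t)\neq0$, and $\ell$ and $\ell'$ are non-zero. The equation $\ell(gv)=0$ defines a proper closed subset of $G_C$, and each of its irreducible components is a union of cosets $gG_0$. The function $\ell'(gv')$ does not vanish identically on any such coset. So the two equations together define a subset of codimension at least two, contrary to Corollary \ref{cor.codim}.
\end{proof}

\end{document}
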